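\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[lemma]{Example}

\newcommand{\ot}{\otimes}
\newcommand{\eps}{\epsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\GK}{\operatorname{GKdim}}
\newcommand{\Hom}{\operatorname{Hom}}

\begin{document}

\title[Quotient rings of noetherian Hopf algebras]{An uncertainty principle for Hopf algebras and artinian quotient rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It is a long-standing question whether a noetherian Hopf algebra $H$ has an artinian classical quotient ring. We show that it does, and that this ring is quasi-Frobenius, whenever $H$ has finite Gelfand--Kirillov dimension or, more generally, satisfies a F{\o}lner condition. The field is arbitrary, and we assume no polynomial identity, filtration or supply of finite-dimensional modules. The main tool is an uncertainty principle: if $D,E$ are finite-dimensional right coideals and $U\subseteq D^n$, $K\subseteq E^n$ annihilate each other, then $\dim U/\dim D+\dim K/\dim E\le n$. We obtain it by translating an extremal pair $(U,K)$ by a point of the quantum group with values in a simple artinian ring. In finite Gelfand--Kirillov dimension the method answers two further questions: $H$ is finitely generated as an algebra, and it is faithfully flat over all of its Hopf subalgebras. It is also flat over all of its coideal subalgebras.
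\end{abstract}
\maketitle

\section{Introduction}\label{secintro}

An affine group scheme of finite type has no embedded components, because translations move any one point to any other. At the opposite extreme, Larson and Sweedler \cite{LS} showed that every finite-dimensional Hopf algebra is a Frobenius algebra. Both facts can be read as statements about rings of fractions. If $N$ is the prime radical of a noetherian ring and $\CC(I)$ is the set of elements that are regular modulo an ideal $I$, then the noncommutative form of having no embedded components is
\begin{equation}\label{small} \CC(N)\subseteq \CC(0), \end{equation}
and by Small's theorem \cite{Sma} this holds exactly when the ring has an artinian classical quotient ring. A noetherian algebra can be very far from this, even in finite Gelfand--Kirillov (GK) dimension, since there is a quotient of $U(\mathfrak{sl}_2)$ that embeds in no artinian ring at all \cite{DS}. Whether every noetherian \emph{Hopf} algebra has an artinian, or even quasi-Frobenius, quotient ring is one of the basic open problems to have grown out of the work of Brown and Goodearl \cite{BG}. Two others are whether a noetherian Hopf algebra is finitely generated as an algebra, asked by Wu and Zhang \cite{WZ}, and whether it is faithfully flat over its Hopf subalgebras. We refer to the surveys \cite{Bro,Goo} and to \cite{Sk2} for background.

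Positive answers have so far needed extra structure. Wu and Zhang \cite{WZ} obtained a quasi-Frobenius quotient ring for finitely generated noetherian Hopf algebras with a polynomial identity, and homological methods also apply in the presence of a suitable filtration, see \cite{BZ}. The work closest to ours is that of Skryabin \cite{Sk2}, who treated noetherian Hopf algebras that are residually finite-dimensional. For these he constructed the quotient ring, and deduced flatness over right noetherian right coideal subalgebras and faithful flatness in the case of Hopf subalgebras. His translations are supplied by finite-dimensional modules, which can be scarce already for quantised coordinate rings at generic $q$. Finite generation is due to Molnar \cite{Mol} in the commutative case, and see \cite{JZ} for the pointed case. As far as we know, all three questions were open for noetherian Hopf algebras of finite GK dimension. In this paper we answer all three affirmatively for that class, over any field.

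Our main idea, in Section~\ref{secunc}, is to translate by an algebra map $H\to\Lambda$, where $\Lambda$ is a simple artinian algebra that may be infinite-dimensional over its centre. Goldie's theorem provides many such maps. They do not give automorphisms of $H$, but they do act on the linear algebra of finite-dimensional coideals, where an extremal configuration is unique and so cannot move. The outcome, Theorem~\ref{thmunc}, is the inequality
\[ \frac{\dim U}{\dim D}+\frac{\dim K}{\dim E}\le n \]
for mutually annihilating subspaces $U\subseteq D^n$ and $K\subseteq E^n$, where $D,E$ are finite-dimensional right coideals. For a finite group, it contains the uncertainty principles of Donoho and Stark \cite{DoS} and Meshulam \cite{Mes}, and analytic inequalities of this kind for Kac algebras are in \cite{LW}. No growth condition is involved at this stage.

Next, in Section~\ref{secquot}, we assume that $H$ has almost invariant finite-dimensional right coideals, a property that we call amenability and that holds automatically in finite GK dimension. Related F{\o}lner conditions for Hopf algebras appear in \cite{Kye,Bar2}. Our inequality then makes the density of a submodule into an additive dimension, in the manner of Elek's rank for amenable groups \cite{Ele}, and shows that row rank equals column rank. This leads to Theorem~\ref{thmmain}: \emph{every amenable noetherian Hopf algebra has a quasi-Frobenius classical quotient ring}. It follows that its minimal prime factors all have the GK dimension of $H$, and that $H$ is semiprime if its global dimension is finite.

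In Section~\ref{secflat} we apply the same dimension to subalgebras. Theorem~\ref{thmflat} says that \emph{a noetherian Hopf algebra of finite GK dimension, or of locally subexponential growth, is finitely generated, flat over every one-sided coideal subalgebra and faithfully flat over every Hopf subalgebra}. The subalgebras are not assumed to be noetherian. We do not settle the three questions in the absence of a growth or amenability hypothesis, and we describe what remains in Section~\ref{secrem}.

\section{Algebraic preliminaries}\label{secpre}

We work over an arbitrary field $k$, to which unadorned $\ot$ and $\dim$ refer. Noetherian and artinian always mean on both sides. General references are \cite{Mon} for Hopf algebras and \cite{GW} for noetherian rings.

\subsection{Hopf algebras}\label{prehopf}
We write $\Delta h=h_1\ot h_2$ for the coproduct of a Hopf algebra $H$, $\eps$ for its counit and $S$ for its antipode, and $m\mapsto m_0\ot m_1$ for a right coaction. A \emph{coideal} is a subspace $Z$ with $\Delta Z\subseteq Z\ot H+H\ot Z$ and $\eps Z=0$, and a \emph{biideal} is an ideal that is also a coideal. The ideal generated by a coideal is a biideal. A \emph{right coideal} is a subspace $D$ with $\Delta D\subseteq D\ot H$. If $D\ne0$ then $\eps(D)\neq0$, since $h=\eps(h_1)h_2$.

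For brevity, a nonzero finite-dimensional right coideal will be called a \emph{window}. Products of right coideals are right coideals, and every finite subset of a comodule lies in a finite-dimensional subcomodule. We regard $H^n=k^n\ot H$ as a right comodule componentwise. Its elements are rows when we use the left module structure and columns when we use the right one. By the fundamental theorem of Hopf modules, a left Hopf module is isomorphic to $H\ot W$ as a module and comodule for some vector space $W$, and likewise on the right.

We will use two cases of Skryabin's theorem \cite[Theorem~A]{Sk1}: the antipode of a noetherian Hopf algebra is injective, and the antipode of a Hopf algebra with an artinian classical quotient ring is bijective.

\subsection{Quotient rings}\label{prering}
Let $R$ be a noetherian ring with prime radical $N$. It has finitely many minimal primes $P$, some product of these is zero, and $\CC(N)=\bigcap_P\CC(P)$. By Goldie's theorem each prime factor of $R$ has a simple artinian quotient ring, and an essential ideal of a semiprime factor contains a regular element. One always has $\CC(0)\subseteq\CC(N)$, and Small's theorem says that $R$ has an artinian classical quotient ring $Q$ if and only if \eqref{small} holds. In that case $Q/QP$ is the Goldie quotient ring of $R/P$ for each minimal prime $P$.

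We write $l(\ )$ and $r(\ )$ for left and right annihilators. An artinian ring is \emph{quasi-Frobenius} if $l(r(L))=L$ and $r(l(K))=K$ for all left ideals $L$ and right ideals $K$, or equivalently if it is self-injective. We will also need Schofield's theorem \cite[Chapter~7]{Sch} that every artinian $k$-algebra embeds in a simple artinian $k$-algebra.

\subsection{Growth and amenability}\label{pregrowth}
Let $V$ run over the finite-dimensional subspaces of an algebra that contain $1$, and let $V^j$ denote here the span of the $j$-fold products. The GK dimension is $\sup_V\limsup_j\log\dim V^j/\log j$. The algebra has \emph{locally subexponential growth} if $(\dim V^j)^{1/j}\to1$ for every $V$, which is certainly so when the GK dimension is finite.

We call a right coideal subalgebra $A\subseteq H$, for instance $H$ itself, \emph{amenable} if for every finite-dimensional subspace $C\subseteq A$ containing $1$ and every $\eta>0$ there is a window $E\subseteq A$ with
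\begin{equation}\label{folner} \dim CEC\le(1+\eta)\dim E. \end{equation}
If $H$ has locally subexponential growth then every right coideal subalgebra $A$ is amenable. Indeed, we may enlarge $C$ to a window in $A$. If \eqref{folner} failed for every power $E$ of $C$, then the dimensions of these powers would grow exponentially.

\section{Uncertainty principle for coideals of $H$}\label{secunc}

In this section we bound the size of two subspaces that annihilate each other. We first show that the best possible pair cannot be improved by allowing coefficients in a simple artinian ring, and then use the coproduct to produce a pair with such coefficients.

\subsection{Orthogonal pairs over a simple artinian algebra $\Lambda$}
Fix a bilinear map $b:V\times W\to F$ of finite-dimensional vector spaces, and real numbers $s,t>0$. For a simple artinian $k$-algebra $\Lambda$, we extend $b$ by
\[ b(v\ot\lambda,w\ot\mu)=b(v,w)\ot\lambda\mu, \]
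and write $\dim_\Lambda$ for the length of a $\Lambda$-module divided by the length of $\Lambda$. An \emph{orthogonal pair over $\Lambda$} consists of a left submodule $U\subseteq V\ot\Lambda$ and a right submodule $K\subseteq W\ot\Lambda$ with $b(U,K)=0$. Its \emph{weight} is $s\dim_\Lambda U+t\dim_\Lambda K$, which takes only finitely many values.

If $(U,K)$ and $(U',K')$ are orthogonal pairs then so are $(U\cap U',K+K')$ and $(U+U',K\cap K')$, and the sum of the two weights is unchanged. Hence, among the pairs of maximal weight there is one, $(U_\Lambda,K_\Lambda)$, whose second member contains that of every other. Necessarily $U_\Lambda=\{u\mid b(u,K_\Lambda)=0\}$. This is the familiar maximal destabilising subobject for a representation of a Kronecker quiver, with stability as in \cite{Kin}, and the next lemma is a version of its compatibility with base change.

\begin{lemma}\label{lempair}
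The maximal weight does not depend on $\Lambda$, and $K_\Lambda=K_k\ot\Lambda$.
\end{lemma}
\begin{proof}
Let $w$ be the maximal weight over $k$. We first claim that if $Z\supseteq k$ is a field and $(U,K)$ is an orthogonal pair over $Z$ of weight at least $w$, then its weight is $w$ and $K\subseteq K_k\ot Z$.

Suppose that $[Z:k]=r$ is finite. Choose a nonzero $k$-linear form $\ell$ on $Z$ and bases $\{z_i\}$, $\{z'_i\}$ with $\ell(z_iz'_j)=\delta_{ij}$. We write $u=\sum u^i\ot z_i$ for $u\in U$ and $v=\sum v^i\ot z_i'$ for $v\in K$. Applying $\id\ot\ell$ to $b(u,v)=0$ gives $\sum_i b(u^i,v^i)=0$. It follows that
\[ U_i=\{u^i\mid u\in U,\ u^j=0\text{ for }j<i\},\qquad K_i=\{v^i\mid v\in K,\ v^j=0\text{ for }j>i\} \]
form an orthogonal pair over $k$ for each $i$. As $\sum\dim U_i=r\dim_ZU$ and $\sum\dim K_i=r\dim_ZK$, the weight of $(U,K)$ is the average of the weights of these $r$ pairs. So all of these weights equal $w$. In particular, $v^r\in K_k$ for every $v\in K$. Reordering the bases gives the same for every coordinate, so that $K\subseteq K_k\ot Z$.

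For general $Z$, take $Z$-bases of $U$ and $K$. Consider the $k$-subalgebra of $Z$ generated by their coordinates and by the inverse of a nonzero maximal minor of each. If $K\not\subseteq K_k\ot Z$, we also adjoin the inverse of a nonzero coordinate of the image in $(W/K_k)\ot Z$ of a basis vector of $K$. Reducing modulo a maximal ideal of this finitely generated algebra gives an orthogonal pair of the same weight over a finite extension of $k$, and preserves any failure of the containment. The claim now follows from the finite case.

Finally, let $\Lambda$ be simple artinian with centre $Z$. For a unit $\lambda$, the pair $(U_\Lambda\lambda^{-1},\lambda K_\Lambda)$ is orthogonal and of maximal weight, so $\lambda K_\Lambda\subseteq K_\Lambda$. Since $\Lambda$ is additively generated by its units, $K_\Lambda$ is a sub-bimodule, and hence so is $U_\Lambda$. But $\Lambda$ is a simple bimodule with endomorphism ring $Z$, so these sub-bimodules are obtained by extension of scalars from an orthogonal pair over $Z$. Its weight is at least that of $(U_k\ot\Lambda,K_k\ot\Lambda)$, which is $w$. By the claim, the maximal weight over $\Lambda$ is $w$ and $K_\Lambda\subseteq K_k\ot\Lambda$. The reverse inclusion then holds by the definition of $K_\Lambda$.
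\end{proof}

\subsection{Translation by a $\Lambda$-valued point}
We say that $H$ is \emph{inner artinian} if no nonzero coideal is killed by all algebra maps from $H$ to simple artinian $k$-algebras. This is inner faithfulness in the sense of Banica and Bichon \cite{BB}, imposed on the family of all such maps. It holds, for example, if $H$ embeds in a simple artinian algebra.

\begin{theorem}\label{thmunc}
Let $H$ be an inner artinian Hopf algebra with injective antipode, and let $D,E$ be windows. If $U\subseteq D^n$ and $K\subseteq E^n$ are subspaces such that $\sum_{i=1}^n u^iv^i=0$ for all $u=(u^i)\in U$ and $v=(v^i)\in K$, then
\[ \frac{\dim U}{\dim D}+\frac{\dim K}{\dim E}\le n. \]
\end{theorem}
\begin{proof}
We take $b:D^n\times E^n\to DE$ to be $b(u,v)=\sum u^iv^i$, with $s=1/\dim D$ and $t=1/\dim E$. It is enough to prove the inequality for $(U,K)=(U_k,K_k)$. The main step is to show that this $K$ is a subcomodule.

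Let $\phi:H\to\Lambda$ be an algebra map with $\Lambda$ simple artinian. Then $\delta=(\id\ot\phi S^2)\Delta$ is an algebra map $H\to H\ot\Lambda$. We define endomorphisms of $H\ot\Lambda$ by
\[ \tau_L(h\ot\lambda)=h_1\ot\lambda\,\phi(S^2h_2),\qquad \tau_R(h\ot\lambda)=h_1\ot\phi(S^2h_2)\lambda, \]
which are left and right $\Lambda$-linear respectively. Both are injective, with left inverses
\[ h\ot\lambda\mapsto h_1\ot\lambda\,\phi(Sh_2),\qquad h\ot\lambda\mapsto h_1\ot\phi(S^3h_2)\lambda, \]
because $(S^2h_2)(Sh_1)=S(h_1Sh_2)=\eps(h)$ and $(S^3h_1)(S^2h_2)=\eps(h)$. They also preserve $D\ot\Lambda$ and $E\ot\Lambda$. Applying them componentwise, we obtain submodules
\[ U'=\tau_L(U\ot\Lambda)=\Lambda\,\delta(U)\subseteq D^n\ot\Lambda,\qquad K'=\tau_R(K\ot\Lambda)=\delta(K)\Lambda\subseteq E^n\ot\Lambda \]
with $\dim_\Lambda U'=\dim U$ and $\dim_\Lambda K'=\dim K$. They are orthogonal, since $b(\delta u,\delta v)=\delta(b(u,v))=0$. By Lemma~\ref{lempair}, the pair $(U',K')$ has maximal weight over $\Lambda$ and therefore
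\begin{equation}\label{fixed} \delta(K)\subseteq K\ot\Lambda. \end{equation}

Now choose a basis $\{e_j\}$ of $E^n$ whose first $q$ members span $K$, and write the coaction as $e_j\mapsto\sum_ie_i\ot c_{ij}$. Since $\Delta c_{ij}=\sum_l c_{il}\ot c_{lj}$ and $\eps c_{ij}=\delta_{ij}$, the elements $c_{ij}$ with $j\le q<i$ span a coideal $Z$. Then $S^2Z$ is also a coideal, and \eqref{fixed} says that it is killed by every $\phi$. Our hypotheses give $Z=0$, so $K$ is a subcomodule.

Let $W=\eps(K)\subseteq k^n$, with $\eps$ applied componentwise. For $v\in K$ we have $v_0\ot v_1\in K\ot H$. On the one hand $v=\eps(v_0)v_1$, so that $K\subseteq (W\ot H)\cap E^n=W\ot E$. On the other hand $\eps(v)=v_0Sv_1\in KH$, so that $b(U,W)=0$ and hence $U\subseteq W^\perp\ot D$. The weight of $(U,K)$ is therefore at most $(n-\dim W)+\dim W=n$.
\end{proof}

\begin{corollary}\label{corunc}
With $H,D,E$ as in Theorem~\ref{thmunc}, every nonzero $a\in D$ has $\dim aE\ge\dim E/\dim D$ and $\dim Ea\ge \dim E/\dim D$.
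\end{corollary}
\begin{proof}
Take $n=1$ and the pairs $(ka,\,r(a)\cap E)$ and $(l(a)\cap E,\,ka)$.
\end{proof}

\begin{example}
A finite-dimensional Hopf algebra embeds in a matrix algebra, so we can take $E=H$ to obtain $\dim(aH)\dim D\ge\dim H$. For $H=kG$, the windows are the spans of the nonempty subsets of $G$. We recover the fact \cite{Mes} that the rank of $a\neq0$ in the regular representation times the size of its support is at least $|G|$.
\end{example}

\section{The quotient ring $Q$ of an amenable Hopf algebra}\label{secquot}

In Sections~\ref{secdens} and~\ref{secreg}, we assume that $H$ is noetherian, amenable and inner artinian. Its antipode is injective, so Theorem~\ref{thmunc} applies. We then show in Section~\ref{secnil} that the third assumption follows from the other two.

\subsection{Density of a submodule}\label{secdens}
For each pair $\alpha=(C,\eta)$, choose a window $E_\alpha$ satisfying \eqref{folner}. These pairs form a directed set, with $C$ increasing and $\eta$ decreasing, and we take all limits along a fixed ultrafilter containing its tails. Thus $\dim CE_\alpha C/\dim E_\alpha\to1$ for every finite-dimensional $C$ containing $1$. The \emph{density} of any subspace $L\subseteq H^n$ is
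\[ d(L)=\lim\frac{\dim(L\cap E_\alpha^n)}{\dim E_\alpha}. \]

\begin{proposition}\label{proprank}
(i) For an $m\times n$ matrix $X$ over $H$, the four numbers
\[ \lim\frac{\dim XE_\alpha^n}{\dim E_\alpha},\qquad \lim\frac{\dim E_\alpha^mX}{\dim E_\alpha},\qquad d(XH^n),\qquad d(H^mX) \]
are equal, say to $\rk X$. The kernels $\{v\in H^n\mid Xv=0\}$ and $\{u\in H^m\mid uX=0\}$ have densities $n-\rk X$ and $m-\rk X$.

(ii) If $L\subseteq H^n$ is a left or right submodule then
\[ d(L)=\sup_D\frac{\dim(L\cap D^n)}{\dim D}, \]
where $D$ runs over all windows. In particular, $d(L)=0$ only if $L=0$.
\end{proposition}
\begin{proof}
Denote the first two numbers in (i) by $\rho,\rho'$ and the supremum in (ii) by $d^+(L)$. The two kernels have densities $n-\rho$ and $m-\rho'$ by linear algebra. If $C$ is spanned by $1$ and the entries of $X$, then $XE_\alpha^n\subseteq XH^n\cap(CE_\alpha)^m$, which gives $\rho\le d(XH^n)$.

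Next, for any window $D$, we apply Theorem~\ref{thmunc} to $\{u\in E_\alpha^m\mid uX=0\}$ and $XH^n\cap D^m$. In the limit, this says that $\dim(XH^n\cap D^m)/\dim D\le\rho'$. Hence
\[ \rho\le d(XH^n)\le d^+(XH^n)\le\rho'. \]
In the same way, using $H^mX\cap D^n$ and $\{v\in E^n_\alpha\mid Xv=0\}$,
\[ \rho'\le d(H^mX)\le d^+(H^mX)\le\rho. \]
So equality holds throughout. This proves (i), and also (ii) since every submodule is finitely generated.
\end{proof}

This allows us to extend the density to abstract modules. We state the result for left modules, the case of right modules being the same.

\begin{lemma}\label{lemadd}
There is a function $d\ge0$ on isomorphism classes of finitely generated left $H$-modules, additive on short exact sequences, such that $d(L'/L)=d(L')-d(L)$ for all submodules $L\subseteq L'\subseteq H^n$. Let $P$ be a prime ideal and $M$ a finitely generated $H/P$-module. Then $d(M)=0$ if and only if $d(H/P)=0$ or $M$ is a torsion $H/P$-module.
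\end{lemma}
\begin{proof}
Let $Y$ be a finite-dimensional generating subspace of $L'/L$. Choose an $m\times n$ matrix $X$ whose rows generate $L'$ and have images spanning $Y$, and let $C$ be spanned by $1$ and its entries. Both $E_\alpha^mX$ and $L'\cap E_\alpha^n$ lie in $L'\cap(E_\alpha C)^n$. By Proposition~\ref{proprank}, the dimensions of all three spaces divided by $\dim E_\alpha$ tend to $d(L')$. Comparing their images in $L'/L$, we find that
\[ \lim\frac{\dim E_\alpha Y}{\dim E_\alpha}=d(L')-d(L). \]
The left side does not involve the presentation of the module and the right side does not involve $Y$, so this number depends only on the isomorphism class. Additivity follows on writing a module as $H^n/L$ and a submodule as $L'/L$.

Put $R=H/P$. If $d(R)=0$ then $d(M)=0$ by additivity. If $c\in R$ is regular then $Rc\cong R$ and so $d(R/Rc)=0$, and a finitely generated torsion module is a quotient of a finite direct sum of such modules. Conversely, if $M$ is not torsion then a finite direct sum $M^j$ contains a free module of rank one after tensoring with the simple artinian quotient ring of $R$. Clearing a denominator shows that $M^j$ contains a copy of $R$, whence $d(M)\ge d(R)/j$.
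\end{proof}

Note that $d(H/P)=1-d(P)$ has the same value for $H/P$ as a left module and as a right module.

\subsection{Regular elements and annihilators}\label{secreg}
We now play the two sides against each other, as in the classical arguments with symmetric dimension functions \cite{KLS}.

\begin{lemma}\label{lemreg}
Suppose that $c\in H$ is regular modulo every minimal prime $P$ with $d(H/P)>0$. Then $c$ is regular.
\end{lemma}
\begin{proof}
Choose minimal primes with $P_1\cdots P_t=0$ and let $I_j=P_{j+1}\cdots P_t$. Then $0=I_0\subseteq\cdots\subseteq I_t=H$ and $I_j/I_{j-1}$ is a left $H/P_j$-module. If $d(H/P_j)>0$, let $T_j/I_{j-1}$ be its torsion submodule, and otherwise let $T_j=I_j$. In either case, $d(T_j)=d(I_{j-1})$ by Lemma~\ref{lemadd}, and left multiplication by $c$ is injective on $I_j/T_j$. Hence $r(c)\cap I_j\subseteq T_j$ and
\[ \dim(r(c)\cap E_\alpha)\le\sum_{j=1}^t\big(\dim(T_j\cap E_\alpha)-\dim(I_{j-1}\cap E_\alpha)\big). \]
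So $d(r(c))=0$. As $r(c)$ is a right ideal, it vanishes by Proposition~\ref{proprank}(ii). The same argument with sides exchanged gives $l(c)=0$.
\end{proof}

\begin{proposition}\label{propQ}
$H$ has an artinian classical quotient ring $Q$. Moreover:

(i) $d(H/P)>0$ for every minimal prime $P$;

(ii) a finitely generated left module $M$ with $d(M)=0$ has $Q\ot_HM=0$, and similarly for right modules;

(iii) $Q$ is quasi-Frobenius.
\end{proposition}
\begin{proof}
Lemma~\ref{lemreg} gives \eqref{small}, so $Q$ exists.

(i) Suppose that $d(H/P)=0$. There is an element $c\in P$ that is regular modulo all the other minimal primes. Indeed, if there are any others then $P$ has essential image modulo their intersection, and if not then we take $c=0$. By Lemma~\ref{lemreg} this $c$ is regular, contradicting $\CC(0)\subseteq\CC(P)$.

(ii) $M$ has a finite filtration in which each factor $M'$ is an $H/P$-module for some minimal prime $P$. Here $d(M')=0$, so $M'$ is torsion by (i) and Lemma~\ref{lemadd}. Hence $Q\ot_HM'=(Q/QP)\ot_{H/P}M'=0$.

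(iii) Write a left ideal of $H$ as $L=H^mX$ with $X$ a column. Then Proposition~\ref{proprank}(i) gives $d(r(L))=1-d(L)$. Likewise $d(l(K))=1-d(K)$ for a right ideal $K$. Thus $d(l(r(L)))=d(L)$, and (ii) gives $Q\,l(r(L))=QL$. Writing elements of $Q$ as fractions on the appropriate side, the annihilators in $Q$ are
\[ r_Q(QL)=r(L)Q,\qquad l_Q(KQ)=Q\,l(K). \]
Every left ideal of $Q$ has the form $QL$, so each is its own double annihilator. The same applies to right ideals.
\end{proof}

\subsection{Passage through the nilpotent biideal $J$}\label{secnil}
Now let $H$ be any noetherian Hopf algebra, with prime radical $N$. The sum $J$ of all biideals contained in $N$ is a nilpotent biideal. We write $\pi:H\to\bar H=H/J$ for the quotient bialgebra. Part (i) of the next lemma includes a case of known criteria for a biideal to be a Hopf ideal, compare \cite{Nic,Sk1}, and we give the short argument.

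\begin{lemma}\label{lemJ}
(i) $\bar H$ is an inner artinian Hopf algebra.

(ii) Each $J^i/J^{i+1}$ is free of finite rank as a left and as a right $\bar H$-module.

(iii) If $H$ is amenable then so is $\bar H$.
\end{lemma}
\begin{proof}
(i) Let $C\subseteq H$ be a finite-dimensional subcoalgebra. The convolution algebra $\Hom(C,\bar H)$ is a finitely generated left $\bar H$-module, and $\sigma(f)=f*\pi$ is an automorphism of this module with inverse $f\mapsto f*\pi S$. Let $B$ be the submodule of maps vanishing on the coideal $C\cap J=\ker\pi|_C$. Then $\sigma B\subseteq B$, and the ascending chain $\sigma^{-j}B$ stabilises, so $\sigma^{-1}B=B$. As $B$ contains the unit for convolution, it contains $\pi S|_C$. Thus $S(J)\subseteq J$ and $\bar H$ is a Hopf algebra.

A coideal of $\bar H$ killed by all maps to simple artinian algebras lies in every prime ideal, by Goldie's theorem. It therefore generates a biideal inside $N/J$, which is zero by the maximality of $J$.

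(ii) The algebra map $(\pi\ot\id)\Delta$ is a left $\bar H$-coaction on $H$. It sends $J$ into $\bar H\ot J$, and hence $J^i$ into $\bar H\ot J^i$. So $J^i/J^{i+1}$ is a left Hopf module over $\bar H$, of the form $\bar H\ot W_i$. Here $W_i$ is finite-dimensional since $J^i$ is a finitely generated left ideal. On the right we use $(\id\ot\pi)\Delta$.

(iii) Let $E$ be a window and $\bar E=\pi(E)$, which is a window of $\bar H$. The coaction in (ii) sends $E\cap J^i$ into $\bar E\ot J^i$. So the image $y$ in $\bar H\ot W_i$ of an element of $E\cap J^i$ has $(\Delta\ot\id)y\in\bar E\ot\bar H\ot W_i$. Applying $\eps$ to the middle factor gives $y\in\bar E\ot W_i$. Therefore $\dim E\le\nu\dim\bar E$, where $\nu=\sum_{i\ge0}\dim W_i$ is finite. If $E$ satisfies \eqref{folner} then
\[ \dim\pi(C)\bar E\pi(C)-\dim\bar E\le\dim CEC-\dim E\le\eta\nu\dim\bar E, \]
and $\eta$ was arbitrary.
\end{proof}

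\begin{theorem}\label{thmmain}
Let $H$ be an amenable noetherian Hopf algebra, for example a noetherian Hopf algebra of finite GK dimension. Then $H$ has a quasi-Frobenius classical quotient ring. Moreover, $H$ is inner artinian, so that the results of Sections~\ref{secdens} and~\ref{secreg} apply to it, and its antipode is bijective.
\end{theorem}
\begin{proof}
By Lemma~\ref{lemJ}, Proposition~\ref{propQ} applies to $\bar H$, whose prime radical is $N/J$. Hence any $c\in\CC(N)$ has regular image in $\bar H$. By Lemma~\ref{lemJ}(ii), multiplication by $c$ on either side is injective on every $J^i/J^{i+1}$, and so $c$ is regular in $H$. Thus $H$ has an artinian classical quotient ring $Q$, and its antipode is bijective by Section~\ref{prehopf}.

By Schofield's theorem, $Q$ embeds in a simple artinian algebra. So $H$ is inner artinian, and we can apply Proposition~\ref{propQ} a second time, now to $H$ itself, to see that $Q$ is quasi-Frobenius.
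\end{proof}

\begin{corollary}
Let $H$ be as in Theorem~\ref{thmmain}. Every nonzero one-sided ideal has GK dimension $\GK H$ as an $H$-module, and $\GK H/P=\GK H$ for every minimal prime $P$. If $H$ has finite global dimension then it is semiprime.
\end{corollary}
\begin{proof}
The GK dimension can be computed using the powers $E$ of windows containing $1$. The first statement then follows from Corollary~\ref{corunc}. The second follows from
\[ \dim (E+P)/P\ge d(H/P)\dim E, \]
which is Proposition~\ref{proprank}(ii), together with $d(H/P)>0$. Finally, if $H$ has finite global dimension then so does its localisation $Q$. A quasi-Frobenius ring of finite global dimension is semisimple, so $H$ is semiprime.
\end{proof}

\begin{example}
Suppose that $\operatorname{char}k\ne2$ and let $H$ be generated by $g^{\pm1},x$ with
\[ x^2=0,\quad gx=-xg,\quad \Delta g=g\ot g,\quad\Delta x=x\ot1+g\ot x. \]
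Here $J=N=xH$, $\bar H=k[g^{\pm1}]$ and $\nu=2$. The elements $g^i$ for $0\le i\le j$ and $xg^i$ for $0\le i<j$ span a window of dimension $2j+1$, and these windows satisfy \eqref{folner} for large $j$. They meet $N$ in dimension $j$, so $d(N)=\frac12$. As $N^2=0$, we can take both $U$ and $K$ in Theorem~\ref{thmunc} to be this intersection, and the inequality reads $2j/(2j+1)\le1$. The quotient ring is $Q=k(g)\oplus xk(g)$, whose only proper nonzero one-sided ideal $xQ$ is its own annihilator.
\end{example}

\section{Flatness over coideal subalgebras $A\subseteq H$}\label{secflat}

Proposition~\ref{proprank}(ii) holds for all windows, including those that lie in a small subalgebra. We now use this to compare linear equations over $A$ with the same equations over $H$. Passing through the quotient ring in order to prove flatness follows the strategy of \cite{MW,Sk2}.

\subsection{Flatness of $Q$ and transfer to $H$}
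We first work with any subalgebra that has its own almost invariant windows.

\begin{proposition}\label{propflat}
Let $H$ be an amenable noetherian Hopf algebra and $A$ an amenable right coideal subalgebra. Then $H$ is flat as a left and as a right $A$-module.
\end{proposition}
\begin{proof}
We start by showing that $Q$ is a flat left $A$-module. Let $X$ be a $1\times n$ matrix over $A$, and let $K_A\subseteq A^n$ and $K\subseteq H^n$ be the sets of solutions of $Xv=0$. Take a window $C\subseteq A$ containing $1$ and the entries of $X$, and a window $E\subseteq A$ satisfying \eqref{folner}. Since $XE^n\subseteq XH^n\cap CE$ and $CE$ is a window, Proposition~\ref{proprank} gives $\dim XE^n\le(\rk X)\dim CE$. Using it again,
\[ d(K_AH)\ge\frac{\dim(K_A\cap E^n)}{\dim E}=n-\frac{\dim XE^n}{\dim E}\ge n-(1+\eta)\rk X. \]
As $\eta$ is arbitrary and $d(K)=n-\rk X$, we have $d(K/K_AH)=0$. So $KQ=K_AQ$ by Proposition~\ref{propQ}(ii). Taking a common right denominator, every solution of $Xv=0$ in $Q^n$ lies in $KQ$, and hence in $K_AQ$. This is the equational criterion for $Q$ to be flat as a left $A$-module.

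Now let $V$ be a right $A$-module, and make $V\ot H$ a right $A$-module by $(v\ot h)a=va_1\ot ha_2$. There is an isomorphism of right $H$-modules, natural in $V$,
\begin{equation}\label{theta} (V\ot H)\ot_AH\cong(V\ot_AH)\ot H, \end{equation}
where $H$ acts on the last factor. The maps in the two directions are
\begin{align*}
(v\ot h)\ot_A g&\mapsto(v\ot_ASh_1)\ot h_2g,\\
(v\ot_Ah)\ot g&\mapsto(v\ot S^{-1}h_2)\ot_A h_1g.
\end{align*}
They are well defined because the first leg of an iterated coproduct of $a\in A$ lies in $A$ and can be moved across $\ot_A$, while $a_1Sa_2\ot a_3=1\ot a$ and $a_1\ot(S^{-1}a_3)a_2=a\ot1$. They are mutually inverse because $h_1\ot(Sh_2)h_3=h\ot1$ and $h_3\ot(S^{-1}h_2)h_1=h\ot1$.

Tensoring \eqref{theta} over $H$ with $Q$ gives $(V\ot H)\ot_AQ\cong(V\ot_AH)\ot Q$. The left side is an exact functor of $V$, and hence so is $V\ot_AH$. Thus $H$ is flat on the left. For the other side, we apply this to $A^{\rm op}\subseteq H^{\rm op}$, noting that $H^{\rm op}$ is a Hopf algebra since $S$ is bijective.
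\end{proof}

\subsection{Faithful flatness and finite generation}
Recall that a \emph{relative Hopf module} is a right $A$-module and right $H$-comodule $M$ such that $(ma)_0\ot(ma)_1=m_0a_1\ot m_1a_2$. Examples are $H/A$, and the module $V\ot H$ above with coaction $\id\ot\Delta$. The following variant of an argument of Masuoka and Wigner \cite{MW} will serve for both of our remaining results.

\begin{lemma}\label{lemMW}
In the setting of Proposition~\ref{propflat}, suppose that $A$ is a sub-bialgebra and that $M$ is a relative Hopf module with $M\ot_AH=0$. Then for each $m\in M$ there is an $x\in A$ with $\eps(x)=1$ and $mx_1\ot x_2=0$.
\end{lemma}
\begin{proof}
Let $W$ be a finite-dimensional subcomodule containing $m$, and let $I=\{a\in A\mid Wa=0\}$. Then $A/I$ embeds in $M^{\dim W}$, so $(A/I)\ot_AH=0$ by flatness and hence $I\ne0$. For $a\in I$ and $w\in W$ we have $w_0a\ot w_1=0$. Applying the coaction to the first factor gives $w_0a_1\ot w_1a_2\ot w_2=0$, and therefore
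\[ wa_1\ot a_2=w_0a_1\ot(S^{-1}w_2)w_1a_2=0. \]
So $I$ is a nonzero right coideal. It contains an element $x$ with $\eps(x)=1$, and this has the required property.
\end{proof}

\begin{theorem}\label{thmflat}
Let $H$ be a noetherian Hopf algebra of finite GK dimension, or more generally of locally subexponential growth. Then:

(i) $H$ is flat on both sides over every left or right coideal subalgebra;

(ii) $H$ is faithfully flat on both sides over every Hopf subalgebra, and every Hopf subalgebra is noetherian;

(iii) $H$ is finitely generated as an algebra.
\end{theorem}
\begin{proof}
(i) All right coideal subalgebras are amenable by Section~\ref{pregrowth}, so Proposition~\ref{propflat} applies. For left coideal subalgebras we use $H^{\rm cop}$.

(ii) Let $A$ be a Hopf subalgebra and $V$ a right $A$-module with $V\ot_AH=0$. By \eqref{theta}, Lemma~\ref{lemMW} applies to $M=V\ot H$. For $m\in M$ and $x$ as in that lemma, $m=mx_1Sx_2=0$. Hence $V=0$ and $H$ is faithfully flat on the left. For the other side we use $H^{\rm op\,cop}$. By faithful flatness, one-sided ideals of $A$ are recovered by intersection from their extensions to $H$, so $A$ is noetherian.

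(iii) Write $H^+=\ker\eps$. Choose a finite-dimensional subcoalgebra $C$ containing $1$ and a set of generators of $H^+$ as a left ideal. The subalgebra $A$ generated by $C$ is a sub-bialgebra with $HA^+=H^+$, where $A^+=A\cap H^+$. Hence $M=H/A$ satisfies $M=MA^+$. Define $p:M\to M\ot_AH$ by $p(m)=m_0\ot_A Sm_1$. Then
\[ p(ma)=m_0\ot_Aa_1(Sa_2)(Sm_1)=\eps(a)p(m), \]
so $p=0$. As $m\ot_A1=p(m_0)m_1$, it follows that $M\ot_AH=0$.

By Lemma~\ref{lemMW}, for each $h\in H$ there is an $x\in A$ with $\eps(x)=1$ and $hx_1\ot x_2\in A\ot A$. Then $h=hx_1Sx_2\in A\,S(A)$. Thus $H$ is generated by the finite-dimensional space $C+S(C)$.
\end{proof}

\begin{example}
Part (i) does not extend to all amenable noetherian Hopf algebras. Let $G$ be a polycyclic group that is not virtually nilpotent, so that $H=kG$ is noetherian and amenable but has exponential growth. By \cite{Ros}, $G$ contains a free monoid on two generators $a,b$, whose span $A$ is a sub-bialgebra. The right ideal $aA\oplus bA$ is free of rank two. If $H$ were flat as a left $A$-module then $H\oplus H$ would embed in $H$ as a right module, which is impossible for a noetherian ring.
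\end{example}

\section{Concluding remarks}\label{secrem}

We have seen that the homogeneity of a group scheme has a usable substitute for Hopf algebras with few finite-dimensional modules. A point with values in a simple artinian ring suffices to force an extremal annihilating pair to come from subcomodules, and F{\o}lner windows turn the resulting inequality into an additive dimension. This settled the questions on quotient rings, finite generation and faithful flatness for all noetherian Hopf algebras of finite GK dimension.

These questions remain open without a growth hypothesis. For the quotient ring, Theorem~\ref{thmunc} and the first two parts of Lemma~\ref{lemJ} hold in general, and what is missing is a source of windows. We know of no noetherian Hopf algebra that fails to be amenable. For group algebras there is none, because Bartholdi \cite{Bar1} showed that a non-amenable group $G$ admits an injective module map $(kG)^{n+1}\to(kG)^n$ for some $n$. An analogue of this for Hopf algebras, combined with Theorem~\ref{thmmain}, would answer the quotient ring question in full.

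Another direction is the conjecture of Brown and Goodearl \cite{BG,Bro} that noetherian Hopf algebras are Artin--Schelter Gorenstein. Theorem~\ref{thmmain} can be viewed as the Gorenstein property at the generic points. The density $d$ does not detect torsion modules, so going further would need a form of the uncertainty principle that also controls lower-order terms in their growth.

\end{document}
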